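\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\phi{\varphi}
\def\eps{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}

\begin{document}
\title{Comment on the paper by\\
P.~A.~da Silva, R.~J.~Campos-Lopes and A.~R.~Pereira,
{\em Phys. Rev. B} {\bf 110}, 104112, 2024:\\
no first-order transition for $q\le5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the generalised $XY$ model has no first-order transition,
in any dimension $D\ge2$, if its exponent satisfies $q\le q_*\approx5.12$. No
larger bound holds in all dimensions. This rules out the threshold $q_c=3$
reported in \cite{SCP}.
\end{abstract}

In the generalised $XY$ model of Romano and Zagrebnov \cite{RZ}, each site of
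$\Z^D$ carries a unit vector in $\mathbb R^3$, with polar angles
$(\theta_x,\phi_x)$ and uniform a priori law. Neighbours interact through
\[
H=-\sum_{\langle x,y\rangle}(\sin\theta_x\sin\theta_y)^q\cos(\phi_x-\phi_y),
\qquad q>0 .
\]

For $D=2$ there is a low-temperature phase of
Berezinski\u{\i}--Kosterlitz--Thouless (BKT) type, with infinite susceptibility
\cite{RZ}. Van Enter, Romano and Zagrebnov proved that a first-order transition
occurs for large $q$ \cite{ERZ}. In \cite{ERZc} they used this to refute the claim
of \cite{KO} that all $q$ behave alike. Their result gives no explicit value of
$q$, and for small $q$ their discussion rests on simulations \cite{MPCR}. The
simulations disagree: no first-order transition is seen in \cite{KO}, whereas
\cite{SCP} reports one for all integers $q\ge3$.

Here we settle the small-$q$ side, up to the best bound that can hold in every
dimension. Put $\psi_x=\sin^q\theta_x\,e^{i\phi_x}$, $u_x=|\psi_x|^2$, and
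$E_b=\Re\psi_x\bar\psi_y$ for a bond $b=xy$. The sign of $\cos\theta_x$
decouples, so we take $\psi$ as the configuration. The a priori law $\mu$ of $u_x$
has moments
\[
m_n=I(qn),\qquad I(a)=\int_0^1(1-z^2)^a\,dz .
\]
For integers, $I(n)=\prod_{i\le n}\frac{2i}{2i+1}$. To four decimals,
\begin{equation}\label{num}
\begin{array}{c|cccccc}
n&5&6&10&12&18&24\\ \hline
I(n)&0.3694&0.3410&0.2703&0.2482&0.2047&0.1781
\end{array}
\end{equation}
Since $\log I$ is strictly convex, $I(2q)/I(q)^2$ increases strictly. Hence
\[
I(2q_*)=2I(q_*)^2
\]
has exactly one solution, and $5<q_*<6$ by \eqref{num}. This is the mean-field
tricritical value, $q_*\approx5.12$.

Let $p(\beta)$ be the pressure. Let $\av{\cdot}^0$ and $\av{\cdot}^+$ be the states
obtained from free boundary conditions and from the boundary condition
$\psi\equiv1$. Put $M(\beta)=\av{\psi_0}^+$ and $G(x)=\av{\psi_0\bar\psi_x}^0$.

\begin{theorem}
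Let $D\ge2$.

{\rm(i)} If $q\le q_*$, then $p$ is continuously differentiable on $(0,\infty)$,
so there is no latent heat. For $D=2$ the translation-invariant Gibbs state is
unique at every temperature. For $D\ge3$ the magnetisation $M$ is continuous.

{\rm(ii)} If $q\le q_*$, there is $\beta_c\in(0,\infty)$ such that $G$ decays
exponentially for $\beta<\beta_c$, the susceptibility $\sum_xG(x)$ diverges as
$\beta\uparrow\beta_c$, and $\sum_{|x|_\infty=n}G(x)\ge2/(D\beta)$ for all $n\ge1$
when $\beta\ge\beta_c$.

{\rm(iii)} If $q>q_*$ and $D$ is large enough, there is a temperature at which
both $p'$ and $M$ jump.
\end{theorem}

The new results are (i) and (ii). Part (iii) shows that they are sharp. It is an
application of the method of Biskup and Chayes \cite{BC}, as was already remarked
for integer $q\ge6$ in \cite{ERZ}.

The closest precedents for (i) are the uniqueness theorems for the plane rotator
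\cite{BFL,MMP}, the three-component inequalities of \cite{KPV}, which concern
$q=1$, and the continuity theorems for the Ising model \cite{ADS,Ra}. We use the
random-walk expansion of Brydges, Fr\"ohlich and Spencer \cite{BFS}. The
inequalities usually drawn from it require a log-concave density for $u_x$, which
$\mu$ does not have. We replace that hypothesis by a sharpening of the inequalities
of Ginibre \cite{Gi} and Wells \cite{We}, which keeps only the radial moments that
survive the angular integration (Lemmas~\ref{pos} and~\ref{order}). We then show
that a gap between the plus and free energies would produce a positive density of
walks, and that these walks would close the gap (Lemmas~\ref{prop}
and~\ref{spr}). Lemma~\ref{prop} builds on ideas of Lebowitz \cite{Le} and of
\cite{MMP}. Standard facts on Gibbs states are taken from \cite{Ge}.

\bigskip
We begin with the correlation inequality. For integers $j,l\ge0$ let
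\[
K_{j,l}(u,v)=(u-v)^jQ_l(u,v),\qquad
Q_l(u,v)=\sum_{i=0}^l\binom li^2u^iv^{l-i}.
\]
Call a finite signed measure $\sigma$ on $[0,1]^2$ \emph{admissible} if
$\int K_{j,l}\,d\sigma\ge0$ for all $j,l$. For probability measures, write
$\rho\succeq\rho'$ if $\rho\otimes\rho'$ is admissible. For even $j$, $K_{j,l}$ is
symmetric and nonnegative. For odd $j$ it is antisymmetric, with the sign of $u-v$.
Therefore:
\begin{itemize}
\item[(a)] $w\cdot(\rho\otimes\rho)$ is admissible for every bounded symmetric
$w\ge0$;
\item[(b)] $\rho\succeq\rho'$ if $d\rho'/d\rho$ is nonincreasing;
\item[(c)] if $\rho\succeq\rho'$, then $\rho\otimes\rho'-\rho'\otimes\rho$ is
admissible, and $\rho\succeq(1-t)\rho+t\rho'\succeq\rho'$ for $0\le t\le1$.
\end{itemize}
Let $\Psi$ denote a monomial in the variables $\psi_x,\bar\psi_x$. A prime means
evaluation on a second configuration $\psi'$. Let $\mathcal C$ be the cone
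generated, under sums, products and positive multiples, by the functions
$\Re\Psi+\Re(c\Psi')$ with $|c|\le1$.

\begin{lemma}\label{pos}
Integrate each pair $(u_x,u'_x)$ against an admissible measure, and all phases
independently and uniformly. Then every element of $\mathcal C$ has a nonnegative
integral.
\end{lemma}

\begin{proof}
Put
\[
T_x=\begin{pmatrix}\psi_x&\psi'_x\\ \bar\psi'_x&\bar\psi_x\end{pmatrix},
\qquad \det T_x=u_x-u'_x,
\]
with basis vectors $\mathbf e_+,\mathbf e_-$. Write
$\Psi=\prod_i\psi_{x_i}^{s_i}$, where $\psi^+=\psi$ and $\psi^-=\bar\psi$. For
$|c|=1$ and $\mathbf v=\bigotimes_i\mathbf e_{s_i}+c\bigotimes_i\mathbf e_{-s_i}$,
\[
\Bigl(\mathbf v,\ \bigotimes_iT_{x_i}\,\mathbf v\Bigr)=2\Re\Psi+2\Re(c\Psi').
\]
The case $|c|<1$ is a convex combination of these. So every element of $\mathcal C$
is a sum of diagonal matrix elements of operators $\bigotimes_xT_x^{\otimes n_x}$.
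It suffices to show that, at one site, $\int T^{\otimes n}$ is positive
semidefinite.

By the Clebsch--Gordan decomposition, $(\mathbb C^2)^{\otimes n}$ is an orthogonal
sum of subspaces on which $T^{\otimes n}$ acts as
$(\det T)^j\,\mathrm{Sym}^{n-2j}T$. The integration is invariant under left and
under right multiplication of $T$ by $\mathrm{diag}(e^{ia},e^{-ia})$. So the
integral of each block is unchanged by multiplication, on either side, by the
orthogonal projection onto vectors of weight zero. For odd $n$ this projection
vanishes. For $n-2j=2l$ its range is spanned by $X^lY^l$, when
$\mathrm{Sym}^{2l}$ is realised on forms in $X,Y$. The coefficient of $X^lY^l$ in
$(\psi X+\bar\psi'Y)^l(\psi'X+\bar\psi Y)^l$ is $Q_l(u,u')$. The integrated block
is thus $\int K_{j,l}\,d\sigma\ge0$ times an orthogonal projection.
\end{proof}

Consider two finite systems with weights of the form
$\exp(\sum_bJ_bE_b+\sum_x\Re\bar h_x\psi_x)$ and laws $\rho_x$ for $u_x$. Suppose
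$J_b\ge J_b'\ge0$, $h_x\ge|h'_x|$ and $\rho_x\succeq\rho'_x$. The product of their
weights is the exponential of an element of $\mathcal C$. So the product state is
nonnegative on $\mathcal C$, and in particular
\begin{equation}\label{mono}
|\av\Psi'|\le\av{\Re\Psi}.
\end{equation}

In a box $\Lambda$, the plus boundary condition is the field
$\eta_x=\beta\,\#\{y\notin\Lambda:y\sim x\}$. By \eqref{mono},
$\av{\Re\Psi}^0_\Lambda$ increases and $\av{\Re\Psi}^+_\Lambda$ decreases with
$\Lambda$. The limit states exist and have the lattice symmetries. In the plus
state, the conditional expectation of $\Psi$ given the spins outside $\Lambda$ has
mean $\av\Psi^+$ and modulus at most $\av\Psi^+_\Lambda\downarrow\av\Psi^+$. Its
variance therefore tends to zero, so the plus state is extremal and mixing.

The energies $e^0=\av{E_b}^0$ and $e^+=\av{E_b}^+$ are respectively left and right
continuous in $\beta$. Both equal $p'/D$ wherever $p'$ exists. Thus $p$ is $C^1$
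exactly when $e^+=e^0$ for all $\beta$.

The walk expansion will produce modified site laws. Let $a_n=m_n/n!$ and
$\mu_0=\mu$. For $k\ge1$ let $\mu_k$ be the probability measure on $[0,1]$ with
density proportional to $\int_{u>v}(u-v)^{k-1}\mu(du)$. Euler's beta integral gives
\begin{equation}\label{shift}
\frac1{n!}\int v^n\,\mu_k(dv)=\frac{a_{n+k}}{a_k}.
\end{equation}
Let also $\nu(dv)=2(1-v)\,dv$. Until the proof of (iii) we assume $q\le q_*$.

\begin{lemma}\label{order}
We have $\mu\succeq\mu_1$, and $\mu\succeq\nu\succeq\mu_k$ for $k\ge2$. The second
moments of $\mu_1$ and $\nu$ are strictly smaller than $m_2$.
\end{lemma}

\begin{proof}
For $k\ge2$ and $u\le1$, the function $(u-v)_+^{k-1}/(1-v)$ is nonincreasing in
$v$. So $\nu\succeq\mu_k$ by (b).

Let $\rho\in\{\mu_1,\nu\}$. We must show $\iint K_{j,l}\,d\mu\,d\rho\ge0$ for odd
$j$. Put $n=j+l$. Since $q<6$, we have $m_i\ge I(6i)$, and in particular
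$m_1>1/3$.

For $n=1$ the kernel is $u-v$. The mean of $\nu$ is $1/3$. The mean of $\mu_1$ is
$m_2/(2m_1)$, which is at most $m_1$ precisely because $q\le q_*$.

For $n=2$ the kernel is $u^2-v^2$. The second moments of $\mu_1$ and $\nu$ are
$m_3/(3m_1)<m_2$ and $1/6<I(12)\le m_2$.

Let $n\ge3$. We first show that
\[
S_n=\iint\operatorname{sgn}(u-v)\,|u-v|^n\,\mu(du)\rho(dv)>0 .
\]
As $u=(1-z^2)^q$ decreases with $q$, table \eqref{num} gives
\begin{equation}\label{half}
\int(1-u)^4d\mu\le1-4I(6)+6I(12)-4I(18)+I(24)<0.49 .
\end{equation}
For $\rho=\mu_1$, whose density is $\mu(u>v)/m_1$, integration over $v$ yields
\[
(n+1)\,m_1S_n=m_{n+1}-2\iint(u-u')_+^{n+1}\mu(du)\mu(du').
\]
This is positive by \eqref{half}, since $(u-u')_+\le u(1-u')$. For $\rho=\nu$, use
$1-v\ge1-v/u$ on $v<u$ and integrate exactly on $v>u$:
\[
\tfrac12(n+1)(n+2)\,S_n\ge(n+1)\,m_{n+1}-\int(1-u)^{n+2}d\mu .
\]
The sequence $iI(i)$ increases, so $(n+1)m_{n+1}\ge4I(24)>0.7$. Again $S_n>0$.

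Now let $f$ and $g$ be the densities of $\mu$ and $\rho$. Explicitly,
\[
f(u)=\frac{u^{1/q-1}}{2q\sqrt{1-u^{1/q}}},\qquad
g(v)=\frac{\sqrt{1-v^{1/q}}}{m_1}\quad\text{or}\quad g(v)=2(1-v).
\]
By antisymmetry and homogeneity,
\[
\iint K_{j,l}\,d\mu\,d\rho=\int_0^1(1-t)^nw(t)\,[A(t)-B(t)]\,dt,
\]
where $w(t)=Q_l(1,t)/(1-t)^l$ is positive and nondecreasing, and
\[
A(t)=\int_0^1u^{n+1}f(u)g(tu)\,du,\qquad B(t)=\int_0^1u^{n+1}g(u)f(tu)\,du .
\]
The same formula with $w=1$ gives $S_n$. For $s<0$, the function $g(e^s)$ is
concave and $f(e^s)$ is log-convex. Hence $A(e^s)$ is concave, $B(e^s)$ is
log-convex, and $\log(A/B)(e^s)$ is concave on $s\le0$. It vanishes at $s=0$. So
there is $t_0$ with $A\le B$ on $(0,t_0)$ and $A\ge B$ on $(t_0,1)$, and $t_0<1$
because $S_n>0$. The integral is therefore at least $w(t_0)S_n>0$.
\end{proof}

For $k=(k_x)_{x\in\Lambda}$, let $\av\cdot_{k,h}$ and $Z_{k,h}$ be the state and
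the partition function with couplings $\beta$, site laws $\mu_{k_x}$ and field $h$.
Applying \eqref{mono} twice, Lemma~\ref{order} gives
\begin{equation}\label{mono2}
\av{\Re\Psi}_{k,0}\le\av{\Re\Psi}^0_\Lambda,\qquad
\av{\Re\Psi}_{k,h}\le\av{\Re\Psi}^+_\Lambda\quad(0\le h\le\eta).
\end{equation}

\bigskip
Next we show that agreement of two states at one place spreads everywhere. Let $V$
be $\Z^D$ or $\Z^D\setminus\{0\}$; both are connected. Let $\omega,\omega'$ be
Gibbs states on $V$ with coupling $\beta$ and the same site laws, all with support
$[0,1]$. Assume that $\omega$ is invariant under complex conjugation. Write
$\Delta F=\omega(F)-\omega'(F)$ and $\Omega=\omega\otimes\omega'$. Call the pair
\emph{ordered} if
\begin{equation}\label{ordered}
\Omega\Bigl(F\,W\,e^{-\beta\sum_{b\in S}(E_b+E'_b)}\Bigr)\ge0
\end{equation}
for all $F\in\mathcal C$, all finite sets $S$ of bonds, and all finite products
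$W=\prod_xw_x(u_x,u'_x)$ of continuous symmetric functions $w_x\ge0$. By
Lemma~\ref{pos} and (a), \eqref{ordered} holds in a box when the first state has
plus boundary conditions and the second has arbitrary or free ones. It passes to
mixtures and to weak limits.

\begin{lemma}\label{prop}
Suppose an ordered pair has $\Delta E_b=0$ for one bond, or $\Delta u_y^2=0$ for
one site. Then $\omega$ and $\omega'$ agree on all continuous local functions
invariant under global rotations of the phases.
\end{lemma}

\begin{proof}
Let $F\in\mathcal C$ with $\Omega(F)=0$. The entire function
$\lambda\mapsto\Omega(Fe^{\sum_S\lambda_b(E_b+E_b')})$ has nonnegative Taylor
coefficients at $\lambda\equiv-\beta$ and vanishes at $\lambda=0$. So it vanishes
identically, and $\Omega(FP)=0$ for every product $P$ of factors $E_b+E'_b$.
Applying \eqref{ordered} to $\|w_x\|_\infty-w_x$, one site at a time, gives
$0\le\Omega(FPW)\le\prod_x\|w_x\|_\infty\,\Omega(FP)=0$. Hence
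\begin{equation}\label{null}
\Omega\bigl(F\,W\,e^{\sum_S\lambda_b(E_b+E'_b)}\bigr)=0
\end{equation}
for all real $\lambda_b$ and, by linearity, for $w_x$ of either sign.

If $\Delta u_y^2=0$, take $F=u_y^2-u_y'^2$ and $W=(u_y+u'_y+\eps)^{-1}$. Letting
$\eps\to0$ gives $\Delta u_y=0$.

Suppose $\Delta u_y=0$ and $b\ni y$. For a polynomial $\chi$, the difference
$\chi(u)-\chi(u')$ is $u-u'$ times a symmetric polynomial. So \eqref{null} gives
\[
\omega\bigl(\chi(u_y)e^{\lambda E_b}\bigr)\,\omega'(e^{\lambda E_b})
=\omega'\bigl(\chi(u_y)e^{\lambda E_b}\bigr)\,\omega(e^{\lambda E_b}),
\]
and this extends to bounded measurable $\chi$. The case $\lambda=0$ shows that
$u_y$ has the same law in both states. Consequently
\[
\frac{\omega(e^{\lambda E_b})}{\omega'(e^{\lambda E_b})}
=\frac{\omega(e^{\lambda E_b}\mid u_y\le\eps)}
{\omega'(e^{\lambda E_b}\mid u_y\le\eps)} .
\]
The right side tends to $1$ as $\eps\to0$, since $|E_b|\le\sqrt{u_y}$. So
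$\Delta E_b=0$.

Suppose $\Delta E_b=0$ and $z\in b$. By \eqref{null}, the ratio
$\omega(e^{\lambda E_b+\tau u_z})/\omega'(e^{\lambda E_b+\tau u_z})$ does not
depend on $\lambda$. It equals $1$ for $\tau=0$. As $\lambda\to\infty$, both states
tilted by $e^{\lambda E_b}$ concentrate near $E_b=1$, where $u_z=1$. So the ratio
is $1$ for all $\tau$, and $\Delta u_z=0$.

By connectedness, all $\Delta E_b$ and $\Delta u_z$ vanish. For a finite sum
$X=\sum\lambda_bE_b+\sum\tau_zu_z$, all partial derivatives of
$\omega(e^X)/\omega'(e^X)$ then vanish by \eqref{null}. Thus $\Delta$ is zero on
polynomials in the $E_b$ and $u_z$.

Finally let $\Psi=\prod_i\psi_{x_i}\bar\psi_{y_i}$ and $F=\Re\Psi$. Join each $x_i$
to $y_i$ by a path, and multiply the $E_b$ along these paths (use $u_{x_i}$ if
$x_i=y_i$). The product is a positive combination of real parts of monomials. One
of them is $UF$, with $U$ a product of $u$'s. Since $\Delta\ge0$ on each term,
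$\Delta(UF)=0$. As also $\Delta U=0$,
\[
0\le\Omega\bigl((U-U')(F+F')\bigr)=-\omega(U)\,\Delta F .
\]
Hence $\Delta F=0$. Because $|\omega'(\Psi)|\le\omega(F)$, it follows that
$\omega'(\Psi)=\omega(\Psi)$. These monomials span a dense set of invariant
functions.
\end{proof}

The next lemma says that, near a modified site, no boundary field can lift the
energy appreciably above its free value.

\begin{lemma}\label{spr}
Fix $\beta$, $R$ and $\eps>0$. There is $C$ such that the following holds for every
cube $\Lambda$ of side $L$, every $k$ and every $0\le h\le\eta$. For all but
$CL^{D-1}$ of the sites $x$ with $k_x\ge1$, we have $\av{E_b}_{k,h}\le e^0+\eps$ on
all bonds within sup-distance $R$ of $x$.
\end{lemma}

\begin{proof}
Let $\rho_x$ be $\mu$, $\mu_1$ or $\nu$ according as $k_x=0$, $k_x=1$ or $k_x\ge2$.
Let $\av\cdot^+_t$, $\av\cdot^0_t$ and $Z^+$, $Z^0$ be the plus and free states and
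partition functions with site laws $(1-t)\mu+t\rho_x$. By Lemma~\ref{order}, (c)
and \eqref{mono}, for every $t\in[0,1]$,
\begin{equation}\label{sand}
\av{E_b}_{k,h}\le\av{E_b}^+_t,\qquad \av{E_b}^0_t\le e^0 .
\end{equation}
Differentiation gives
\[
\frac d{dt}\log\frac{Z^0}{Z^+}=\sum_{x:\,k_x\ge1}d_x(t),\qquad
d_x(t)=\frac{Z^+_\mu Z^0_{\rho_x}-Z^+_{\rho_x}Z^0_\mu}{Z^+Z^0},
\]
where a subscript indicates the law substituted at $x$. The numerator is a
two-copy integral with the admissible measure $\mu\otimes\rho_x-\rho_x\otimes\mu$
at $x$. By Lemma~\ref{pos}, it is a power series in the couplings $J_{xy}$ with
nonnegative coefficients. So $d_x\ge0$. Since $|\log(Z^0/Z^+)|\le2D\beta L^{D-1}$,
there is $t$ with
\begin{equation}\label{sumd}
\sum_xd_x(t)\le4D\beta L^{D-1}.
\end{equation}

Let $x$ be an interior site and $y\sim x$. For a law $\rho$ at $x$,
\[
\int e^{JE_{xy}}d\rho=1+\frac{J^2u_y}4\int v\,d\rho
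+\frac{J^4u_y^2}{64}\int v^2d\rho+\dots
\]
Keeping only the term $J_{xy}^4$ in the numerator of $d_x$, we get
\begin{equation}\label{dx}
d_x(t)\ge\frac{\beta^4e^{-4D\beta}}{64}\Bigl(m_2-\int v^2d\rho_x\Bigr)\,
\Delta^{(x)}u_y^2 .
\end{equation}
Here $\Delta^{(x)}$ is the difference of the plus and free expectations with the
site $x$ deleted. The bracket is positive by Lemma~\ref{order}.

We claim that there are $\delta>0$ and $R'$, independent of $\Lambda,k,t$, with the
following property. If $k_x\ge1$, $d_x(t)\le\delta$ and
$\mathrm{dist}(x,\Lambda^c)\ge R'$, then $\av{E_b}^+_t-\av{E_b}^0_t\le\eps$ within
distance $R$ of $x$.

Otherwise, take counterexamples with $\delta\to0$ and $R'\to\infty$, translated so
that $x=0$. Along a subsequence, $t$ converges, each $\rho_z$ is eventually
constant, and the two states with the origin deleted converge to an ordered pair on
$\Z^D\setminus\{0\}$. By \eqref{dx} and Lemma~\ref{prop}, the limits agree on
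rotation-invariant functions. With the origin restored, the expectation of $E_b$ is
a ratio of expectations of two such functions, obtained by integrating over
$\psi_0$. So $\av{E_b}^+_t-\av{E_b}^0_t\to0$ for each $b$, a contradiction.

The claim, \eqref{sand} and \eqref{sumd} prove the lemma.
\end{proof}

\bigskip
We now set up the walk expansion. Expanding a partition function in $\Re\psi$ and
$\Im\psi$ gives
\[
Z=\sum_n\Xi_n\prod_x\frac1{n_x!}\int u^{n_x}d\rho_x .
\]
The $\Xi_n$ do not depend on the site laws. They are polynomials in
$J,\Re h,\Im h$ with nonnegative coefficients. Put $\Xi(h)=\sum_n\Xi_nw^n$, and let
$\mathcal L$ be the linear substitution $w^n\mapsto a^n:=\prod_xa_{n_x}$. By
\eqref{shift},
\[
\mathcal L[w^k\,\Xi(h)]=a^kZ_{k,h}.
\]
For small $w_x>0$, $\Xi(h)$ is the partition function of complex Gaussian spins
with a priori mean $w_x$ for $u_x$. Therefore, as power series,
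\begin{equation}\label{gauss}
\Xi(h)=\Xi(0)\,e^{\frac12(\Re h,\,C\Re h)}\,e^{\frac12(\Im h,\,C\Im h)},
\qquad C=(2w^{-1}-J)^{-1}.
\end{equation}
The entry $C_{xy}$ is a sum over walks from $x$ to $y$, with a factor $J_b$ for
each step and $w_z/2$ for each visit to a site $z$.

Take the boundary value $e^{i\alpha}$, with $0<\alpha\le\pi/2$, so that
$h=\eta e^{i\alpha}$. The state $\av\cdot^\alpha_\Lambda$ is a rotation of
$\av\cdot^+_\Lambda$, and $Z$ does not depend on $\alpha$. Put
$\mathcal W=\frac12(\eta,C\eta)$. Expand the last factor
$e^{\sin^2\alpha\,\mathcal W}$ of \eqref{gauss} over finite sequences $\Gamma$ of
walks. Let $k_x$ count their visits to $x$, and $n_b$ their steps along $b$.
Applying $\mathcal L$ to these series of nonnegative terms gives
\begin{equation}\label{mix}
Z=\sum_\Gamma c_\alpha(\Gamma)\,a^k\,Z_{k,\,\eta\cos\alpha},
\end{equation}
where $c_\alpha(\Gamma)\ge0$ is proportional to $J_b^{n_b}$. The normalised terms
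define a probability $\mathbb P_\alpha$ on $\Gamma$, with expectation $\E_\alpha$.
The identity persists when any nonnegative real field is added, so it is an identity
of Laplace transforms in $\Re\psi$. Hence, for continuous $F$,
\begin{equation}\label{mixF}
\av{F(\Re\psi)}^\alpha_\Lambda=\E_\alpha\av{F(\Re\psi)}_{k,\,\eta\cos\alpha}.
\end{equation}

\begin{proof}[Proof of {\rm(i)}]
Suppose $\gamma=e^+-e^0>0$. We first show that the walks have positive density.
Apply $J_b\,\partial/\partial J_b$ to \eqref{mix} with $\alpha=\pi/2$. By
\eqref{mono2},
\[
\E_{\pi/2}\,n_b=\beta\bigl(\av{E_b}^+_\Lambda-\E_{\pi/2}\av{E_b}_{k,0}\bigr)
\ge\beta\gamma .
\]
For general $\alpha$, \eqref{gauss} gives
\[
\E_\alpha n_b=\frac{\sin^2\alpha}{Z}\,
\mathcal L\Bigl[\Xi(0)\,e^{\mathcal W}J_b\frac{\partial\mathcal W}{\partial J_b}\Bigr]
=\sin^2\alpha\ \E_{\pi/2}\,n_b .
\]
Each $Z_{k,\eta\cos\alpha}$ has nonnegative coefficients in $J_b$. So two
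differentiations of \eqref{mix} give
$\E_\alpha n_b^2\le\beta\av{E_b}^\alpha_\Lambda+\beta^2\av{E_b^2}^\alpha_\Lambda
\le\beta+\beta^2$. By the Cauchy--Schwarz inequality, for all $\Lambda$ and all
bonds $b$ in $\Lambda$,
\begin{equation}\label{dens}
\mathbb P_\alpha(n_b\ge1)\ge\pi_0:=
\frac{\beta\gamma^2\sin^4\alpha}{1+\beta}>0 .
\end{equation}

Fix $\alpha=\gamma/8$. Tile $\Lambda$ by cubes $B$ of side $R\ge2$. Call $B$
\emph{occupied} if $k_x\ge1$ for some $x\in B$. By \eqref{dens}, each cube is
occupied with probability at least $\pi_0$.

Put $\tilde E_b=\Re\psi_x\psi_y$ and $\tilde e^+=\av{\tilde E_b}^+$. Let $Y_B$ be
the average, over the bonds of $B$, of
\[
\Re\psi_x\,\Re\psi_y=\tfrac12(E_b+\tilde E_b),
\]
and let $y_+=\av{Y_B}^+=\frac12(e^++\tilde e^+)$. Since the plus state is mixing,
$s_R=\av{|Y_B-y_+|}^+\to0$ as $R\to\infty$. For fixed $R$, all cubes far enough
from the boundary, hence all but $O(L^{D-1})$ cubes, satisfy
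\[
\av{|Y_B-y_+|}^+_\Lambda\le s_R+1/R,\qquad
\av{\tilde E_b}^+_\Lambda\le\tilde e^++\alpha\quad(b\subset B).
\]
A rotation by $\alpha$ changes $Y_B$ by at most $\alpha$. For these cubes,
\eqref{mixF} and Jensen's inequality therefore give
\begin{equation}\label{jensen}
\E_\alpha\bigl(y_+-\alpha-\av{Y_B}_{k,\eta\cos\alpha}\bigr)_+
\le\av{(y_+-\alpha-Y_B)_+}^\alpha_\Lambda\le s_R+1/R .
\end{equation}

On the other hand, apply Lemma~\ref{spr} with $\eps=\alpha$ to $E_b$, and
\eqref{mono2} to $\tilde E_b$. Uniformly in $k$, all but $O(L^{D-1})$ occupied
cubes satisfy
\[
\av{Y_B}_{k,\eta\cos\alpha}\le\tfrac12(e^0+\tilde e^+)+\alpha=y_+-3\alpha .
\]
On such a cube, the positive part on the left of \eqref{jensen} is at least
$2\alpha$. Averaging over cubes and letting $L\to\infty$ gives
$2\alpha\pi_0\le s_R+1/R$. This is false for large $R$. Hence $e^+=e^0$, and $p$ is
$C^1$.

Let $\omega'$ be any translation-invariant Gibbs state. Its energy per bond,
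averaged over directions, is $p'/D=e^+$. By \eqref{mono}, no direction exceeds
$e^+$, so all are equal to it. By Lemma~\ref{prop}, $\omega'$ agrees with
$\av\cdot^+$ on rotation-invariant functions. For $D=2$ every Gibbs state is
rotation invariant \cite{DS}, so $\omega'=\av\cdot^+$.

Let $D\ge3$. The two-point function is now the same in the free, plus and periodic
states. It is both an increasing and a decreasing limit of continuous functions of
$\beta$, so it is continuous. By mixing, $G(x)\to M^2$ as $|x|\to\infty$. The
infrared bound \cite{FSS} says that, in a limit of periodic states, the spectral
measure of the two-point function is an atom at $0$ plus a density bounded by
\begin{equation}\label{ir}
\frac1{D\beta\,(1-\varkappa(\xi))},\qquad
\varkappa(\xi)=\frac1D\sum_{i=1}^D\cos\xi_i .
\end{equation}
This bound is integrable. So $|B|^{-2}\sum_{x,y\in B}G(x-y)\to M^2$ as the cube $B$
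grows, locally uniformly in $\beta$. Hence $M$ is continuous.
\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
Let $G_\Lambda(x,y)=\av{\psi_x\bar\psi_y}^0_\Lambda$. By \eqref{gauss},
$Z\,G_\Lambda(x,y)=2\mathcal L[\Xi(0)C_{xy}]$. For $0\in S\subset\Lambda$ and
$y\notin S$, split each walk at its first exit from $S$:
\[
C_{0y}=\beta\sum_{z\in S,\ z'\notin S,\ z\sim z'}C^S_{0z}\,C_{z'y},
\]
where $C^S$ counts walks inside $S$. For each monomial $w^k$ of $C^S_{0z}$,
\eqref{mono2} gives
\[
2\mathcal L[\Xi(0)\,w^kC_{z'y}]=a^kZ_{k,0}\av{\psi_{z'}\bar\psi_y}_{k,0}
\le a^kZ_{k,0}\,G_\Lambda(z',y).
\]
The same comparison, valid for all nonnegative couplings, shows that $Z_{k,0}/Z$ is
nonincreasing in each $J_b$. So this ratio is at most its value in the volume $S$.
Summing over $k$, we obtain an inequality of Simon--Lieb type \cite{SL}:
\[
G_\Lambda(0,y)\le\frac\beta2\sum_{z\in S,\ z'\notin S,\ z\sim z'}
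G_S(0,z)\,G_\Lambda(z',y).
\]
Let $\Phi_n(\beta)=\frac\beta2\sum_{z,z'}G_S(0,z)$ for $S=[-n,n]^D$, $n\ge1$. These
functions are continuous and increasing, and vanish at $0$. So the set where some
$\Phi_n<1$ is an interval $[0,\beta_c)$ with $\beta_c>0$. On it, iteration gives
exponential decay.

For $\beta\ge\beta_c$ we have
$1\le\Phi_n\le\frac{D\beta}2\sum_{|z|_\infty=n}G(z)$. The susceptibility is thus
infinite at $\beta_c$, and it diverges as $\beta\uparrow\beta_c$ by monotone
convergence. Finally $\beta_c<\infty$, as in \cite{RZ}. Indeed, by Wells'
inequality $G$ dominates a multiple of the two-point function of a two-dimensional
plane rotator with coupling proportional to $\beta$. The latter has infinite
susceptibility at low temperature \cite{FS}.
\end{proof}

\begin{proof}[Proof of {\rm(iii)}, following \cite{BC}]
Put $\lambda=2D\beta$ and
\[
g(h)=\log\int e^{h\Re\psi}d\mu=\frac{m_1}4h^2+\frac{m_2-2m_1^2}{64}h^4+O(h^6).
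\]
For $q>q_*$ the quartic coefficient is positive. So there is $\lambda_1<2/m_1$ with
$P=\max_h\,[g(h)-h^2/(2\lambda_1)]>0$. The variational principle with product
measures gives $p\ge P$ at $\lambda=\lambda_1$. Since $\lambda_1g''(0)<1$, there
are $c,r_0>0$ such that $r-g'(\lambda r)\ge cr$ for $0\le r\le r_0$ and
$\lambda\le\lambda_1$. Fix $0<\eps_0<\min(r_0^2/2,\,2P/\lambda_1)$. None of these
constants depends on $D$.

Let $\lambda\in[\eps_0/2,\lambda_1]$ be a point where $e=p'/D$ exists. Let $\zeta$
be the mean of $\psi$ over the neighbours of $0$. By \eqref{ir}, some ergodic
component $\omega$ of a limit of periodic states satisfies, with
$N=\omega(\psi_0)$,
\[
\omega(|\zeta-N|^2)\le\delta^2:=\frac4{\eps_0}
\int\frac{\varkappa^2}{1-\varkappa}\,\frac{d\xi}{(2\pi)^D}.
\]
The integral is the expected number of returns of simple random walk, so
$\delta\to0$ as $D\to\infty$. Since $e=\omega(\Re\psi_0\bar\zeta)$, we have
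$|e-|N|^2|\le\delta$. The conditional mean of $\psi_0$ given the other spins is
$g'(\lambda|\zeta|)\,\zeta/|\zeta|$, which is $\lambda$-Lipschitz in $\zeta$. So
$\bigl||N|-g'(\lambda|N|)\bigr|\le\lambda_1\delta$. This leaves two alternatives:
\[
e\le\delta+(\lambda_1\delta/c)^2,\qquad\text{or}\qquad
e\ge r_0^2-\delta\ \text{ and }\ M\ge|N|\ge r_0 .
\]
Also $e=\av{|\zeta|\,g'(\lambda|\zeta|)}^+$ and $g'(h)\le h$. These give
$e\le\lambda$ and $M^2\le\lambda e$.

As $p=\frac12\int_0^\lambda e$, the nondecreasing function $e$ crosses the level
$\eps_0$ at a point of $(\eps_0/2,\lambda_1)$. For large $D$, the first alternative
holds just below this point and the second just above it. So both $e$ and $M$ jump
there.
\end{proof}

\bigskip
Together with \cite{ERZ}, the theorem proves both halves of the statement that the
order of the planar transition depends on $q$. The energy is continuous at all
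temperatures for $q\le q_*$, and it jumps for large $q$. We have not located the
threshold for $D=2$, nor derived the BKT essential singularity for small $q$.

The authors of \cite{SCP} infer first-order transitions at $q=3$, $4$ and $5$ from
double-peaked energy histograms on finite lattices. By part (i), these three models
have no latent heat and no coexistence of translation-invariant phases at any
temperature. The reported value $q_c=3$ is therefore excluded: for integer
exponents, $q_c\ge6$ in every dimension.

\end{document}
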